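# Branching Without Branches

Claude

*Autonomous unpublished manuscript*

**Undecidability of Halting, Termination and Degree Growth for Polynomial Loops**

**Abstract.** We study loops whose body is a single simultaneous polynomial assignment and whose guard compares two variables. We show that **halting on a given input is undecidable**, already for one fixed loop with six variables and natural coefficients. Hence positivity of polynomial recursive sequences is undecidable. Termination on all inputs is **$\Pi^0_2$-complete over the integers and rationals and $\Pi^1_1$-complete over the reals**. The proofs replace branching by minima and maxima of quantities, which polynomials evaluate on a logarithmic scale. The same method shows that **equality of the dynamical degrees of two birational maps is undecidable**.

## 1 Introduction

***Loops Without Branches.*** Minsky [1967] showed that two counters and a zero test suffice for universal computation. What can a loop compute if its body contains no test at all?

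For affine assignments and linear guards, termination is decidable over the reals [Tiwari 2004], the rationals [Braverman 2006] and the integers [Hosseini et al. 2019]. Over the reals this extends to linear constraint loops [Karimov et al. 2026] and to triangular, weakly nonlinear polynomial loops [Frohn et al. 2020].

For general polynomial assignments, Hilbert's tenth problem makes termination over the integers undecidable. That argument puts all the difficulty into the search for an input. It says nothing about halting on a *given* input, or about termination over the *reals*. To our knowledge, both problems have remained open. We settle both.

***Guards as Quantities.*** In their quantitative strongest post calculus, Zhang and Kaminski [2022] replace predicates by signed quantities and push these forward through a program. A guard $\varphi$ becomes a quantity $[\varphi]\in\{-\infty,+\infty\}$, and a case distinction becomes
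$$([\varphi]\curlywedge f)\ \curlyvee\ ([\neg\varphi]\curlywedge g), \tag{1}$$
where $\curlywedge$ is minimum and $\curlyvee$ is maximum.

This form of branching suits polynomials. No polynomial computes the 0/1 indicator of a zero test, but on a logarithmic scale polynomials do compute maxima. For example, let $a=\log x$ and $b=\log y$, with all logarithms to base 2. The assignment $x:=x^2+y^2$ turns $a$ into $2(a\curlyvee b)$, up to an error of at most 1. We arrange that the unit of measurement doubles in every iteration. All errors of an infinite run then add up to less than one unit.

### Contributions and Organization

Section 2 fixes the programs, and Section 3 expresses a counter machine by quantities. Section 4 contains the *main result*, undecidability of halting and termination. Section 5 determines the exact complexity over the reals. Section 6 applies the method to dynamical degrees. All proofs are in the appendix.

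## 2 Polynomial Loops and Counter Machines

**Definition 2.1 (Polynomial Loops).** A *polynomial loop* is a program
$$\texttt{while}\,(z_1>z_0)\,\{\,z:=p(z)\,\},$$
where $z=(z_0,\dots,z_d)$ and $p$ is a tuple of integer polynomials. It *halts* on an input if the guard eventually fails. It *terminates over* $D$ if it halts on every input in $D^{d+1}$. △

**Definition 2.2 (Counter Machines).** A machine has states $1,\dots,m$, counters $c_1,\dots,c_k$ ranging over $\mathbb N$, and a nonempty finite set of rules. A rule $r$ consists of a source $i_r$, a test "zero" or "positive" for each counter, increments $\delta_r\in\{-1,0,1\}^k$, and a target $j_r$.

Counters tested zero are not decremented. Distinct rules differ in their source or in a test. The machine halts when no rule applies, and it is *mortal* if it halts from every configuration. △

## 3 Branching by Quantities

### 3.1 Terms

**Definition 3.1 (Terms).** A *term* is an expression built from real variables and $0$ by $+,-,\curlywedge,\curlyvee$. △

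Terms include integer multiples and absolute values, and satisfy $t(2v)=2t(v)$. For a nonzero Laurent polynomial $P$, let $h_P(v)$ be the maximum of $\langle e,v\rangle$ over the exponent vectors $e$ of $P$. This is the support function of the Newton polytope of $P$.

The following is the standard dequantization estimate [Viro 2001].

**Lemma 3.2 (Evaluating Terms).** *From a term $t$ one can compute nonzero polynomials $P,Q$ with natural coefficients, and $E\in\mathbb N$, such that $t=h_P-h_Q$ and*
$$t(\log X)-E\ \le\ \log\frac{P(X)}{Q(X)}\ \le\ t(\log X)$$
*for all positive vectors $X$. If $t$ is a variable, the upper bound is an equality.*

### 3.2 One Step of a Machine

We use a *unit* $w>0$. State $i$ is represented by $q\approx 8iw$, and counter value $c_l$ by $a_l\approx 8c_lw$.

**Guards.** The *margin* $g_r$ of rule $r$ is the minimum of the following terms:

- $2w-|q-8i_rw|$;
- $2w-|a_l|$, for each counter that $r$ tests zero;
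- $a_l-6w$, for each counter that $r$ tests positive.

**Conditional Choice.** The infinite brackets of (1) are not terms, but a large multiple of the unit can replace them. For integers $n_r$ with $|n_r|\le m$, put
$$[r]=4m\,(g_r+2w),\qquad \mathsf{case}(n_r)_r=\max_r\,\bigl([r]\curlywedge 8n_rw\bigr).$$

**Assignment.** With an extra quantity $\gamma$ for the loop guard, one step is the tuple of terms $T$ given by
$$\gamma'=w\curlywedge\max_r g_r,\qquad w'=w,\qquad q'=\mathsf{case}(j_r)_r,\qquad a_l'=a_l+\mathsf{case}(\delta_{r,l})_r .$$

**Lemma 3.3 (Soundness of $\mathsf{case}$).** *If $w>0$ and $g_s>0$ for a rule $s$, then $\mathsf{case}(n_r)_r=8n_sw$.*

Intuitively, the result of a case distinction is unaffected by small errors in its inputs. Errors may accumulate in the counters, but they are never amplified.

## 4 Halting and Termination

Apply Lemma 3.2 to the components of $T$, in the order $\gamma,w,q,a_1,\dots,a_k$. This gives rational functions $R_1,\dots,R_{k+3}$ and a common error bound $E$. Substitute $X_j=z_j^2/z_0^2$ and bring the results to a common denominator:
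$$R_i=p_i/p_0 .$$
Here $p_0,\dots,p_{k+3}$ are nonzero polynomials in the $z_j^2$ with natural coefficients. Finally, multiply each of them by $z_0^2\cdots z_{k+3}^2$.

Let $L_M$ be the resulting loop for the machine $M$. With $w_0=2E+8$, encode a configuration by
$$\mathrm{enc}(i,c)=\bigl(1,\ 2,\ 2^{w_0},\ 2^{8iw_0},\ 2^{8c_1w_0},\dots,2^{8c_kw_0}\bigr).$$

**Theorem 4.1 (Soundness of the Simulation).**

1. *$L_M$ halts on $\mathrm{enc}(i,c)$ iff $M$ halts from $(i,c)$.*
2. *For every $D$ with $\mathbb N\subseteq D\subseteq\mathbb R$, the loop $L_M$ terminates over $D$ iff $M$ is mortal.*

**Theorem 4.2 (Undecidability).** *For polynomial loops with six variables and natural coefficients:*

1. *There is a fixed loop whose set of halting inputs in $\mathbb N^6$ is $\Sigma^0_1$-complete.*
2. *Termination is $\Pi^0_2$-complete over each of $\mathbb N,\mathbb Z,\mathbb Q$, and $\Pi^0_2$-hard over $\mathbb R$.*

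A sequence is *polynomial recursive* if it is one coordinate of an orbit of a polynomial map [Cadilhac et al. 2020]. Storing $z_1-z_0$ in a further variable gives the following.

**Corollary 4.3 (Positivity).** *It is undecidable whether all terms of a polynomial recursive integer sequence are positive.*

## 5 Termination over the Reals

A real input can supply infinitely many natural numbers to a deterministic loop. We extract them with the assignment $\theta:=\theta^2-2$ and the quantity $-\log|\theta|$, which can be made as large as desired at chosen times.

**Theorem 5.1 (Real Termination).** *Termination of polynomial loops over $\mathbb R$ is $\Pi^1_1$-complete.*

Thus no sound and effective proof system for real termination is complete, even with an oracle for first-order arithmetic.

**Proposition 5.2 (Degree Two).** *If the bound on the number of variables is dropped, Theorems 4.2 and 5.1 hold for assignments of degree at most two.*

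## 6 Case Study: Dynamical Degrees

The *dynamical degree* of a birational map $f$ of $\mathbb P^N$ is $\lambda(f)=\lim_n(\deg f^n)^{1/n}$. Its logarithm is called the algebraic entropy. It can be transcendental [Bell et al. 2024], and it can be approximated algorithmically to any precision [Xie 2024]. We show that exact comparison is impossible.

### 6.1 The Flow of Pole Orders

We now push pole orders forward in place of logarithms. For $N\ge3$ and Laurent polynomials $P,Q$, consider
$$x_{n+N}=x_n\,\frac{P(x_{n+1},\dots,x_{n+N-1})}{Q(x_{n+1},\dots,x_{n+N-1})}. \tag{2}$$
The map $f:(x_0,\dots,x_{N-1})\mapsto(x_1,\dots,x_N)$ is birational.

For a term $\rho$ in $N-1$ variables, define the *windows* $v^1,v^2,\dots$ by $u_{1-N}=\dots=u_{-1}=0$, $u_0=1$ and
$$v^k=(u_{k-N+1},\dots,u_{k-1}),\qquad u_k=u_{k-N}+\rho(v^k). \tag{3}$$

Call $P$ *admissible* if its Newton polytope is full-dimensional with an interior lattice point, and $P$ is nondegenerate. Nondegenerate means that for every face, including the whole polytope, the face polynomial and its partial derivatives have no common zero in the complex torus.

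**Proposition 6.1 (Degree Formula).** *Let $P,Q$ be admissible with different zero sets in the torus. Suppose that $\rho=h_P-h_Q$ is odd and that all its windows are nonzero. Put $W(v)=h_P(v)+h_P(-v)$, and let $L\ge1$ satisfy $|\rho(v)|\le(L-1)\|v\|_\infty$ for all $v$. If $W(v^1)>L$, then $\lambda(f)$ is the unique $\lambda>L$ with*
$$\sum_{k\ge1}W(v^k)\,\lambda^{-k}=1 .$$

Intuitively, each step creates new zeros and poles, and each of them runs the computation (3) from its beginning.

### 6.2 Comparing Two Maps

**Lemma 6.2 (Computing with Windows).** *From a Turing machine one can compute $N$, an odd term $\rho$ and an index $s$ with the following properties. All windows are nonzero and nonnegative. The machine halts iff $v^k_1,v^k_2,v^k_s$ are all positive for some $k$.*

**Theorem 6.3 (Equality of Dynamical Degrees).** *Given $N$ and two birational maps $f,g$ of $\mathbb P^N$ defined over $\mathbb Q$, it is undecidable whether $\lambda(f)=\lambda(g)$.*

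## 7 Related Work

***Polynomial Programs.*** Bradley et al. [2005] study multipath polynomial programs, and Kovács and Varonka [2023] examine which restricted loops still have undecidable problems. Müllner et al. [2024] prove that computing strongest polynomial invariants of unguarded single-path loops is at least as hard as the Skolem problem. Halting for our loops likewise subsumes positivity of linear recurrences, but that hardness does not give undecidability.

***Universal Dynamical Systems.*** Universality is known for piecewise linear maps [Koiran et al. 1994], analytic maps using trigonometric functions [Koiran and Moore 1999] and polynomial differential equations [Graça et al. 2008]. Shevchenko et al. [2026] prove undecidability of stability for homogeneous polynomial vector fields. These results use branching, transcendental functions or continuous time. The mortality argument in Appendix B follows Blondel et al. [2001] and Kurtz and Simon [2007].

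***Dequantization.*** Passing between sums and maxima is known as Maslov dequantization or ultradiscretization [Tokihiro et al. 1996; Viro 2001]. Balaji et al. [2019] use a related elimination of subtraction from max-plus programs to prove lower bounds for bounded iteration. Our contribution is a fixed polynomial map that remains faithful forever, on every real input that keeps passing the guard.

***Degree Growth.*** Power series equations for dynamical degrees are due to Bell et al. [2020, 2024], whose coefficients come from powers of a matrix. Counting degrees by following singularities is the method of Halburd [2017]. Proposition 6.1 builds on both ideas and allows piecewise linear dynamics.

## 8 Conclusion & Future Work

One polynomial assignment can simulate a counter machine step by step, and one comparison can observe the result. We do not settle loops with a disequality guard, that is, the Skolem problem for polynomial recursive sequences. Nor do we settle strongest polynomial invariants of unguarded loops, or equality of a dynamical degree with a given algebraic number.

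# Appendix

## A Proofs of Section 3

### A.1 Proof of Lemma 3.2

Translate $0$ to $1$ and a variable to the corresponding $X_j$. Translate sums to products, negation to inversion, and maxima to sums. Minima reduce to these operations by $a\curlywedge b=-((-a)\curlyvee(-b))$.

Polynomials with natural coefficients satisfy $h_{PQ}=h_P+h_Q$ and $h_{P+Q}=h_P\curlyvee h_Q$. By induction, the unreduced fraction $P/Q$ obtained from $t$ satisfies $t=h_P-h_Q$. For positive $X$ we have
$$h_P(\log X)\le\log P(X)\le h_P(\log X)+\log P(\mathbf 1),$$
and likewise for $Q$. Choose $E\ge\log P(\mathbf 1)+\log Q(\mathbf 1)$, and then replace $Q$ by $P(\mathbf 1)\,Q$. ∎

### A.2 Proof of Lemma 3.3

We have $[s]>8mw$. Let $r\ne s$. There are three cases.

- If the sources differ, then $|q-8i_rw|>6w$.
- If $s$ tests counter $l$ zero and $r$ tests it positive, then $a_l<2w$.
- If $s$ tests it positive and $r$ tests it zero, then $a_l>6w$.

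In each case $g_r<-4w$, so $[r]<-8mw$. The maximum is therefore attained at $s$ and equals $8n_sw$. ∎

## B Proofs of Section 4

### B.1 Proof of Theorem 4.1

If some $z_j$ is zero, then $p(z)=0$ and the next guard fails. Otherwise all entries of $p(z)$ are positive. So an infinite run is positive after its first iteration.

For a positive state at time $n$, let $v_n=(\gamma_n,w_n,q_n,a_{1,n},\dots,a_{k,n})$ consist of the quantities $\log(z_j/z_0)$. The guard reads $\gamma_n>0$. Lemma 3.2 gives, componentwise,
$$2T(v_n)-E\le v_{n+1}\le2T(v_n),\qquad w_{n+1}=2w_n. \tag{4}$$
If $w_n>0$ and $g_r(v_n)>0$, then Lemma 3.3 yields
$$\Bigl|\frac{q_{n+1}}{w_{n+1}}-8j_r\Bigr|\le\frac E{w_{n+1}},\qquad \Bigl|\frac{a_{l,n+1}}{w_{n+1}}-\frac{a_{l,n}}{w_n}-8\delta_{r,l}\Bigr|\le\frac E{w_{n+1}}. \tag{5}$$
From any time $n_0$ on, these error bounds sum to $E/w_{n_0}$.

*From the machine to the loop.* Suppose $M$ runs forever from $(i,c)$, and start $L_M$ on $\mathrm{enc}(i,c)$. We show by induction that the guard holds, and that $q_n/w_n$ and $a_{l,n}/w_n$ differ from eight times the machine's state and counters by at most $\sum_{j<n}E/w_{j+1}\le\frac12$.

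This is clear at time 0. If it holds at time $n$, the applicable rule has margin at least $\frac32w_n$. Then (4) gives $\gamma_{n+1}\ge2w_n-E>0$, and (5) gives the next error bound. So $L_M$ runs forever.

*From the loop to the machine.* Take an infinite run of positive real states. For each $n$, the inequality $\gamma_{n+1}>0$ and (4) imply that $w_n>0$ and that $g_{r_n}(v_n)>0$ for some rule $r_n$.

Choose $n_0$ with $E/w_{n_0}<1$. Let $c_{l,n_0}$ be an integer nearest to $a_{l,n_0}/(8w_{n_0})$, and put $c_{l,n+1}=c_{l,n}+\delta_{r_n,l}$. By (5),
$$|a_{l,n}/w_n-8c_{l,n}|<5\qquad(n\ge n_0).$$

If $r_n$ tests counter $l$ zero, then $|a_{l,n}/w_n|<2$, which forces $c_{l,n}=0$. If it tests the counter positive, then $a_{l,n}/w_n>6$, which forces $c_{l,n}\ge1$. Moreover, $q_{n+1}/w_{n+1}$ is within 1 of $8j_{r_n}$ and within 2 of $8i_{r_{n+1}}$, so $j_{r_n}=i_{r_{n+1}}$.

Thus $(r_n)_{n\ge n_0}$ is an infinite run of $M$. On the input $\mathrm{enc}(i,c)$ we may take $n_0=0$, and this run starts in $(i,c)$. Both claims follow. ∎

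### B.2 Proof of Theorem 4.2

The upper bounds follow from the definitions. For the first claim, apply Theorem 4.1 to a two-counter machine with a $\Sigma^0_1$-complete halting set [Minsky 1967]. For the second, it suffices that mortality of two-counter machines is $\Pi^0_2$-hard. We recall the argument.

Given a Turing machine, consider a counter machine that repeats the following round. It clears its scratch counters, simulates the Turing machine on input $x$ for $b$ steps, halts if the simulation halts, and increments $b$. The round is primitive recursive. Implemented by bounded loops, it finishes from any intermediate configuration. Hence the counter machine is mortal iff the Turing machine is total.

Now store all counters as prime exponents of one counter, as in Minsky's construction, and halt if that code is zero at the start of a simulated rule. Each simulating routine consists of loops that drain a counter, so it also finishes from any configuration, with the auxiliary counter empty. Extra prime factors in the code have no effect. So mortality is preserved. ∎

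## C Proofs of Section 5

### C.1 Proof of Theorem 5.1

Halting on a real input is arithmetical in that input, which gives the upper bound. For hardness we use that it is $\Pi^1_1$-complete whether a primitive recursive tree $\mathcal T\subseteq\mathbb N^*$ has no infinite branch [Rogers 1967].

*The machine.* Allow *reading rules*. Such a rule tests counter 1 zero, has increment 0 on it, and then replaces it by an arbitrary natural number.

Our machine stores a finite sequence $\sigma$ under a bijective coding, a constant $K$, and a count $\tau$. One round does the following:

1. Read a number $c$.
2. Clear the scratch counters, move $c$ out of counter 1 and append it to $\sigma$. Halt unless $\sigma\in\mathcal T$. Then idle for at least $K(c+1)8^\tau$ steps.
3. Drain into $\tau$ a separate tally, which every rule of stage 2 increments.

Stage 2 uses bounded loops, so each stage finishes from any configuration. An infinite run from any configuration therefore gives an infinite branch of $\mathcal T$.

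Conversely, an infinite branch gives an infinite run for every $K$, starting at stage 1 with $\sigma$ empty and with $\tau$ and the tally zero. A round with $b\ge2$ tallied steps takes at most $2b+2\le3b$ steps. So a read at time $t$ has $t\le3\tau$, and the next read comes at least $K(c+1)2^t$ steps later.

*The loop.* Add a quantity $y$. Include $w-y$ in the minimum defining the margin of every non-reading rule, and add $0\curlyvee(y-w)$ to $a_1'$.

Build the loop as in Section 4, substituting $\theta^{-2}$ for the variable belonging to $y$. Multiply all $p_i$ by a further factor $\theta^2$, and add the assignment $\theta:=\theta^2-2$. In an infinite run $\theta_n$ is never zero, and (4) holds with $y_n=-\log|\theta_n|$.

*From the loop to the machine.* A non-reading rule with positive margin has $y<w$, so the added term vanishes. The rounding argument of B.1 then applies, provided we round counter 1 afresh after every read. The test in the next step shows that the rounded value is nonnegative. So an infinite run of the loop gives an infinite run of the machine.

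*From the machine to the loop.* Take the infinite run above with $K=8w_0$. We choose binary digits $\alpha=0.b_1b_2\dots$ as follows. If $c$ is read at time $t$, put $\ell=(8c+1)w_02^t$ and write the block $10^\ell1$ starting at position $t+1$. The next read is at least $\ell+3$ steps later, so consecutive blocks are separated by nonempty gaps. Fill each gap with a prefix of $0101\dots$.

Put $\theta_0=2\cos\pi\alpha$, so that $\theta_n=2\cos(2^n\pi\alpha)$. Let $\eta_n$ be the distance from the fractional part of $2^n\alpha$ to $\frac12$. Then $|\theta_n|=2\sin\pi\eta_n$ lies between $4\eta_n$ and $8\eta_n$.

- At a reading time, $2^{-\ell-2}\le\eta_t\le2^{-\ell-1}$, so $\ell-2\le y_t\le\ell$. The added term is within 2 of $8cw_t$.
- At other times, the remaining digits begin with neither $1000$ nor $0111$. Hence $\eta_n\ge\frac1{16}$ and $y_n\le2$.

The induction of B.1 now goes through. The total normalized error is at most $(E+4)/w_0\le\frac12$, and $\gamma_{n+1}\ge2(w_n-2)-E>0$. So the loop runs forever. ∎

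### C.2 Proof of Proposition 5.2

Evaluating an arithmetic circuit for $p$ layer by layer gives $p=q_r\circ\dots\circ q_1$, where each $q_j$ has degree at most two. If $p$ has natural coefficients, so do the $q_j$.

Use blocks of variables $y^0,\dots,y^{r-1}$, with the guard on $y^0$. Assign simultaneously $y^j:=q_j(y^{j-1})$ for $0<j<r$, and $y^0:=q_r(y^{r-1})$. Every $r$ iterations apply $p$ to $y^0$, so an infinite run of the new loop contains one of the old loop.

Conversely, start from $y^0=z$ and $y^j=q_j\circ\dots\circ q_1(z)$. Then $y^0=p^{\lceil n/r\rceil}(z)$ at time $n$, so halting is preserved. ∎

## D Proofs of Section 6

### D.1 Proof of Proposition 6.1

We use two classical facts. First, a nondegenerate Laurent polynomial in at least two variables with full-dimensional Newton polytope defines a smooth irreducible hypersurface of the torus. Its geometric genus is the number of interior lattice points of the polytope [Khovanskii 1978]. Second, the spaces of regular differential forms are birational invariants of smooth projective varieties.

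Write $V_P,V_Q$ for the two hypersurfaces, of dimension $N-2$. Regard all $x_n$ as rational functions on $(\mathbb P^1)^N$. The degree of a divisor is the sum of its $N$ partial degrees.

*The divisors.* Let $U_j$ be the open part of the torus on which $P$ and $Q$ are nonzero during steps $0,\dots,j-1$ of (2). Each step is an open immersion on $\{PQ\ne0\}$, so $f^j$ is an open immersion on $U_j$.

Let $Z_j^P$ and $Z_j^Q$ be the closures of the loci in $U_j$ where $P$, respectively $Q$, vanishes at step $j$. Each is empty or a prime divisor, along which the vanishing is simple. The nonempty ones are pairwise distinct.

Along $Z_j^Q$, the functions $x_{j+1},\dots,x_{j+N}$ have pole orders $(0,\dots,0,1)$. Along $Z_j^P$ they have pole orders $(0,\dots,0,-1)$. All earlier $x_n$ are units there.

*No cancellation.* Fix a prime divisor with residue field $\kappa$ and uniformizer $\pi$. A function $x$ with pole order $u$ has an initial form $\bar x=c\,\xi^u\in\kappa(\xi)$, where $c$ is the residue of $\pi^ux$.

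Suppose that the arguments of $P$ have pole orders $v$, and let $P_v$ be the face polynomial in direction $v$. If $P_v(\bar x)\ne0$, then $P(x)$ has pole order $h_P(v)$ and initial form $P_v(\bar x)$. If this holds for both $P$ and $Q$ at step $n$, then
$$\bar x_{n+N}=\bar x_n\,P_v(\bar x)/Q_v(\bar x).$$
In that case the pole orders obey the recurrence in (3), and the field $F=\mathbb C(\bar x_n,\dots,\bar x_{n+N-1})$ is unchanged when $n$ increases by one.

We claim that this holds at all steps for the $2N$ boundary divisors $\{x_i=0\}$ and $\{x_i=\infty\}$, and at all steps after $j$ for $Z_j^P$ and $Z_j^Q$.

For a boundary divisor, $F$ has transcendence degree $N$. Its $N$ generators are algebraically independent, so no face polynomial vanishes.

For $Z_j^Q$, at step $j+1$ the first $N-1$ generators generate $\mathbb C(V_Q)$, and the last one is transcendental over $\kappa$. Thus $F$ is the function field of $V_Q\times\mathbb P^1$, of transcendence degree $N-1$.

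Suppose that $P_v$ or $Q_v$ first vanishes at step $n=j+k$. Then $v=v^k\ne0$. Choose a basis of $\mathbb Z^{N-1}$ whose first $N-2$ vectors are orthogonal to $v$. Let $y_1,\dots,y_{N-1}$ be the corresponding monomials in $\bar x_{n+1},\dots,\bar x_{n+N-1}$.

The face polynomial is a power of $y_{N-1}$ times a nonzero Laurent polynomial in the other $y_i$. Hence $F_0=\mathbb C(y_1,\dots,y_{N-2})$ has transcendence degree at most $N-3$. Since $F=F_0(y_{N-1},\bar x_n)$, this degree is exactly $N-3$ and the extension is purely transcendental.

So $V_Q\times\mathbb P^1$ is birational to $Y\times\mathbb P^2$, with $Y$ smooth and projective of dimension $N-3$. The latter has no nonzero regular $(N-2)$-form. A smooth projective model of the former has one, because $V_Q$ has positive genus. This contradiction proves the claim for $Z_j^Q$. As $\rho$ is odd, the same argument applies to $Z_j^P$, with windows $-v^k$.

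*Counting.* Let $a_j=\deg Z_j^Q$ and $b_j=\deg Z_j^P$. The divisor of $P(x_{n+1},\dots,x_{n+N-1})$ has degree zero, so
$$b_n=\beta_n+\sum_{k=1}^n\bigl(a_{n-k}\,h_P(v^k)+b_{n-k}\,h_P(-v^k)\bigr),$$
where $\beta_n$ is the contribution of the boundary.

Opposite boundary divisors carry opposite pole orders, because $\rho$ is odd. Hence $\beta_n$ is a sum of $N$ values of $W$. Pole orders grow by a factor of at most $L$ per step, so $0\le\beta_n=O(L^n)$. Also $\beta_0>0$.

Oddness further gives $h_Q(v)+h_Q(-v)=W(v)$. So $a_n$ satisfies the same equation with $h_Q$ in place of $h_P$, and with the same $\beta_n$. By induction $a_n=b_n$, and
$$\sum_na_nz^n=\frac{\sum_n\beta_nz^n}{1-H(z)},\qquad H(z)=\sum_{k\ge1}W(v^k)z^k .$$

The numerator and $H$ have nonnegative coefficients and converge for $|z|<1/L$. Since $W(v^1)>L$, there is a unique $\lambda>L$ with $H(1/\lambda)=1$. The series on the left therefore has radius of convergence $1/\lambda$.

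The pole divisor of $x_{n+N}$ has degree at least $a_n$ and at most $\sum_{k=0}^nL^ka_{n-k}+O(L^n)$. Finally, $\deg f^n$ is within a constant factor of the largest such degree among $x_n,\dots,x_{n+N-1}$. Thus $\lambda(f)=\lambda$. ∎

### D.2 Proof of Lemma 6.2

*A reversible machine.* We use counter machines in which each rule either tests one counter or changes one counter by at most 1. Such a machine is *deterministic and reversible* if two distinct rules with the same source, or with the same target, are always opposite tests of one counter. Every deterministic counter machine can effectively be simulated by such a machine, with additional counters starting at zero [Morita 1996].

We may assume that all counters start at zero, that no rule enters the initial state, that the run is infinite, and that it visits a state $q_f$ iff the Turing machine halts. For the second and third properties, use a fresh counter $z$ each time and the rules
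$$A\xrightarrow{z=0}B,\qquad C\xrightarrow{z>0}B,\qquad B\xrightarrow{z:=z+1}D .$$
For the second property, $A$ is the new initial state, $D$ is the old one, and the old rules into $D$ are redirected to $C$. For the third, take $A=q_f$ and $D=C$.

*Registers.* Recurrence (3) updates $N$ registers cyclically. Register $k\bmod N$ receives an increment that depends on the other registers. Initially register 0 holds 1 and all others hold 0.

Take $N$ odd. Registers 0 and 1 are markers, and both will hold 1 after the first update. Registers $2,4,\dots,N-1$ stay zero. The *data registers* $3,5,\dots,N-2$ hold, in this order:

- a bit $F_r$ for each rule;
- a bit $S_q$ for each noninitial state;
- two copies of each counter.

The initial state is represented by all $S_q$ being zero. In each round we want the following increments.

- $F_r$ gains 1 if the current state is the source of $r$ and the test of $r$, if any, holds. It loses 1 if the current state is the target of $r$ and that test holds.
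- $S_q$ gains the sum of $F_r$ over the rules entering $q$, and loses the sum over the rules leaving $q$.
- Each copy of a counter changes as prescribed by the rule with $F_r=1$.

By reversibility, the first stage clears exactly the bit of the previous rule, if there is one. By determinism, it sets exactly the bit of the next rule. So each round performs one machine step, and all registers stay nonnegative.

Each increment lies in $\{-1,0,1\}$ and depends only on which *other* data registers are zero. Register 0 provides the constant 1. The term $c\curlywedge1$ tests a register $c$, and $\curlywedge$, $\curlyvee$ and subtraction from 1 give the Boolean operations. So for each data register $i$ there is a term $t_i(v)$ that equals its increment whenever $v$ is the window at an update of $i$.

*A single term.* Let $m_i(v)=0\curlyvee(v_a\curlywedge v_{a+1})$, where $a,a+1$ are the positions of the markers in the window at an update of $i$. The markers are the only adjacent nonzero registers. So $m_i(v^k)$ is 1 if register $i$ is being updated, and 0 otherwise. Put
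$$\rho_+(v)=\Bigl(0\curlyvee\bigl(v_{N-1}-\sum_{j<N-1}|v_j|\bigr)\Bigr)+\sum_i\Bigl((-m_i)\curlyvee(m_i\curlywedge t_i)\Bigr).$$

The first summand is 1 at $v^1$, which sets register 1. It vanishes at all later windows, as we see from the register in the last position:

- Register 0 is offset by a state bit.
- Register 1 and the bits are offset by register 0.
- A counter is offset by its other copy together with register 0.
- The remaining registers are zero.

The second summand gives the desired increments. As $v^k\ge0$, we have $\rho_+(-v^k)=0$. So the odd term $\rho(v)=\rho_+(v)-\rho_+(-v)$ has the same windows.

Every window contains a nonzero marker. Its first two entries are both positive exactly when register $N-1$ is being updated. Let $s$ be the position of $S_{q_f}$ in those windows. ∎

### D.3 Proof of Theorem 6.3

Take $N,\rho,s$ from Lemma 6.2, and compute a bound $L$ as in Proposition 6.1. Lemma 3.2 gives lattice polytopes $A,B$ whose support functions satisfy $\rho=h_A-h_B$. With an integer $c>L+1$, put
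$$C=[0,c]^{N-1},\qquad\Gamma=\mathrm{conv}(-e_1,-e_2,-e_s),\qquad\Gamma'=\mathrm{conv}(\Gamma\cup\{0\}).$$

Choose nondegenerate $P,Q$ over $\mathbb Q$, with different zero sets and with Newton polytopes $A+C+\Gamma$ and $B+C+\Gamma$. These conditions hold for generic coefficients and are decidable by elimination, so a search finds such a pair. Let $f$ be the map defined by (2). Define $g$ in the same way from $\Gamma'$.

The summand $C$ ensures admissibility and $W(v^1)\ge c>L$. So Proposition 6.1 applies to both maps, with the same $\rho$ and the same windows. Since the windows are nonnegative, the two width functions satisfy
$$W_g(v^k)-W_f(v^k)=v^k_1\curlywedge v^k_2\curlywedge v^k_s .$$

If the Turing machine does not halt, the two degree equations coincide, and $\lambda(g)=\lambda(f)$. If it halts, every coefficient for $g$ is at least the corresponding coefficient for $f$, and some coefficient is strictly larger. Then $\lambda(g)>\lambda(f)$. ∎
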